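\documentclass[12pt]{article}
\usepackage[a4paper,textwidth=425pt,textheight=650pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\fl{\mathfrak l}\def\fn{\mathfrak n}\def\fp{\mathfrak p}
\def\fq{\mathfrak q}\def\fs{\mathfrak s}\def\fu{\mathfrak u}
\def\fv{\mathfrak v}
\def\cC{\mathcal C}\def\cP{\mathcal P}
\def\Ad{\operatorname{Ad}}\def\vol{\operatorname{vol}}
\def\eps{\varepsilon}

\title{Convergence of tempered periods over\\ arbitrary algebraic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

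\begin{abstract}
Let $H$ be an algebraic subgroup of a reductive group $G$ over a local field of characteristic zero, equipped with a possibly trivial additive character. We determine when integration over $H$ against this character extends continuously to the tempered functions on $G$. This happens if and only if the Benoist--Kobayashi inequality is strict and the unipotent radical of $H$ contains no horospherical subgroup on which the character is trivial. In particular, we characterize the strongly tempered homogeneous spaces, without assuming that $H$ is reductive or spherical.
\end{abstract}

\section*{Introduction}

This article answers the question over which algebraic subgroups $H$ of a reductive group $G$ the matrix coefficients of all tempered representations can be integrated. We treat absolutely convergent integrals, and also integrals that exist only through the oscillation of a character of $H$.

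Sakellaridis and Venkatesh \cite[Sect.~6.2]{SV} call $G/H$ \emph{strongly tempered} if these integrals converge absolutely. The integrals are then the local periods that occur in formulas of Ichino--Ikeda type, and they give the Plancherel formula for $G/H$ in terms of the one for $G$. For reductive $H$ the property is understood. Over $\R$, Benoist and Kobayashi \cite{BK1} showed that the matrix coefficients of compactly supported functions on $G/H$ are square integrable exactly when a piecewise linear inequality
\[
\rho_{\fh}<\rho_{\fg/\fh} \tag{I.1}
\]
holds away from the origin; see also Maeda and Oshima \cite{MO}. For $p$-adic symmetric spaces a criterion is due to Gurevich and Offen \cite{GO}.

For non-reductive $H$, general criteria are known for the weaker property of temperedness. For real groups, $L^2(G/H)$ is tempered if and only if $\rho_{\fh}\le\rho_{\fg/\fh}$, see \cite{BK2}, and Liang \cite{Li} has extended this to induction from arbitrary unitary representations of $H$. Benoist and Liang \cite{BL} express the optimal integrability exponent $p_{G/H}$ of $L^2(G/H)$ through the volume growth of $H$. These results do not tell which subgroups satisfy $p_{G/H}<2$. The functions in (I.1) cannot decide this, since for unipotent $H$ the inequality is vacuous.

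Periods over non-reductive subgroups have been constructed one family at a time. The Whittaker case is treated in \cite[Sect.~6.3]{SV}, \cite{LM} and \cite[Sect.~2.14]{BP2}. The Gan--Gross--Prasad subgroups are treated by Waldspurger \cite{W2} and Beuzart-Plessis \cite{BP}, and further spherical Whittaker inductions by Wan and Zhang \cite{WZ}. In these examples the unipotent radical of $H$ is that of a parabolic subgroup. The estimates of \cite{SV,BP} also give absolute convergence over the kernel of a generic character of a maximal unipotent subgroup $N$. For the related question of convergence over $[N,N]$, see Wallach \cite{Wal}. To our knowledge, no criterion was available for general $H$, or even for general unipotent $H$.

To state our results, let $\ell$ be an algebraic homomorphism from $H$ to the additive group, and let $\psi$ be the associated unitary character. The case $\ell=0$ is allowed. By a \emph{horospherical subgroup} we mean the unipotent radical of a proper parabolic subgroup of $G$.

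Our first result (Theorem \ref{t:main}) is that $f\mapsto\int_H f\psi$ extends continuously to the tempered functions on $G$ if and only if (I.1) holds and $\ell$ is non-zero on each horospherical subgroup contained in the unipotent radical of $H$. It is equivalent that the matrix coefficients of the test vectors of $\mathrm{Ind}_H^G\psi$ lie in $L^2(G)$, or in $L^p(G)$ for some $p<2$. For $\ell=0$ it is also equivalent that $G/H$ is strongly tempered.

Our second result (Theorem \ref{t:saving}) is that convergence always comes with a power saving. For unipotent $H$ the exponent saved depends only on $G$. As applications we obtain a Plancherel formula for all the spaces in question (Corollary \ref{c:planch}) and a criterion for the Whittaker inductions attached to an arbitrary nilpotent orbit (Corollary \ref{c:whit}).

The main point is the unipotent case. The integral of Harish-Chandra's function $\Xi$ over $N$ diverges only logarithmically, and $\Xi$ changes by a bounded factor under bounded left and right translations. We average over such translations twice. The first average shows that almost all of the mass of $\Xi$ on $N$ lies where some simple root coordinate is large. The second shows that the translates of such a point mostly stay far from $H$, or else make $\psi$ oscillate.

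Sections \ref{s:prelim} and \ref{s:periods} contain preliminaries and definitions. The theorems are stated in Section \ref{s:main} and proved in Sections \ref{s:unip}--\ref{s:equiv}.

\section{Weights, unipotent subgroups and polynomials}\label{s:prelim}

Let $F$ be $\R$ or a finite extension of $\mathbb Q_p$, with its normalized absolute value. Complex groups are included by restriction of scalars. We fix a non-trivial unitary character $\psi_F$ of $F$ and an element $t_0\in F$ with $|t_0|>1$. Algebraic groups and their homomorphisms are defined over $F$, and a group and its set of $F$-points are denoted by the same letter. The group $G$ is connected and reductive. Constants implied by $\ll$ and $\asymp$ may depend on the groups and on all auxiliary data that have been fixed.

\subsection{Norms and weights}

We fix a closed embedding $G\subseteq\mathrm{GL}_n$. Let $|\cdot|$ be the operator norm, taken with respect to the Euclidean norm if $F=\R$ and the maximum norm otherwise. Put
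\[
\|g\|=\max(|g|,|g^{-1}|),\qquad \sigma(g)=1+\log\|g\|,\qquad
\Theta(g)=\big|{\textstyle\bigwedge}\Ad(g)\big|^{-1/2},
\]
where $\bigwedge\Ad(g)$ acts on the full exterior algebra of $\fg$. Then $\Theta(gg')\ge\Theta(g)\Theta(g')$, and $\|g\|^{-C}\ll\Theta(g)\le 1$ for some $C$. We call a positive continuous function $w$ on $G$ \emph{moderate} if $w(xgy)\asymp w(g)$ for $g\in G$ and $x,y$ in any fixed compact set. The three functions above are moderate.

For a split torus $T$ let $\fa_T=X_*(T)\otimes\R$, and define $\log:T\to\fa_T$ by $|a^\beta|=e^{\beta(\log a)}$ for all characters $\beta$. For an algebraic $T$-module $V$ we put, as in \cite{BK1},
\[
\rho_V(Y)=\tfrac12\sum_\beta|\beta(Y)|\qquad(Y\in\fa_T),
\]
where $\beta$ runs over the weights of $V$ with multiplicity. We write $\rho_V(a)=\rho_V(\log a)$. If $g$ acts on $V$, then $\delta_V(g)$ denotes the absolute value of its determinant.

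Let $A$ be a maximal split torus of $G$. Then $G=\Omega A\Omega$ for some compact set $\Omega$, and $\Theta(a)\asymp e^{-\rho_{\fg}(a)/2}$ on $A$. We use the following standard estimates of Harish-Chandra; see \cite[Sect.~1.5]{BP} and \cite{W1}. There is a $d>0$ such that
\begin{equation}\label{e:xi}
\Theta\ll\Xi\ll\Theta\sigma^d,\qquad \int_G\Theta^2\sigma^{-d}\,dg<\infty,\qquad
\vol(BgB)\asymp\Theta(g)^{-2}
\end{equation}
for each compact neighborhood $B$ of $1$, and such that
\begin{equation}\label{e:hc}
\delta_{\fn_Q}(a)^{1/2}\int_{N_Q}(\Theta\sigma^{-d})(an)\,dn\ll e^{-\rho_{\fl}(a)/2}\qquad(a\in A)
\end{equation}
for each parabolic subgroup $Q=LN_Q$ whose Levi factor $L$ contains $A$.

\subsection{Unipotent subgroups}

Let $P\supseteq A$ be a minimal parabolic subgroup, $N$ its unipotent radical, and $\Delta$ the set of simple roots of $A$. Opposite subgroups are indicated by a bar. For $\alpha\in\Delta$ let $N_{(\alpha)}\subseteq N$ be the subgroup with Lie algebra $\fg_\alpha+\fg_{2\alpha}$. Let $N_\alpha$ be the unipotent radical of the maximal parabolic subgroup attached to $\alpha$. Its roots are the positive roots that involve $\alpha$. We fix an invariant non-degenerate symmetric form $(\cdot|\cdot)$ on $\fg$.

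\begin{Lemma}\label{l:horo}
Every horospherical subgroup contained in $N$ contains some $N_\alpha$. The space $\fn_\alpha$ is spanned by $\Ad(N)\fg_\alpha$.
\end{Lemma}

\begin{proof}
If $N_Q\subseteq N$, then $\fq=\fn_Q^\perp\supseteq\fn^\perp=\fp$. Hence $Q$ is standard, which gives the first assertion. The span of $\Ad(N)\fg_\alpha$ is an ideal of $\fn$ contained in $\fn_\alpha$. Since $\fn$ is generated by the simple root spaces, the quotient by this ideal has no weight that involves $\alpha$.
\end{proof}

\begin{Lemma}\label{l:thick}
Let $U\subseteq U'$ be unipotent subgroups normalized by a split torus $T$, and let $w$ be moderate. Then for $a\in T$,
\[
\delta_{\fu}(a)^{1/2}\int_Uw(au)\,du\ll e^{-\rho_{\fu'/\fu}(a)}\,\delta_{\fu'}(a)^{1/2}\int_{U'}w(au)\,du.
\]
\end{Lemma}

\begin{proof}
If $\fu\ne\fu'$, then the normalizer of $\fu$ in $\fu'$ is $T$-stable and larger than $\fu$. By induction we may thus assume that $\fu$ is an ideal and $\fu'=\fu\oplus FX$, with $X$ of weight $\beta$. Put $I(t)=\int_Uw(a\exp(tX)u)\,du$. Moving $\exp(tX)$ to the right shows that $I(t)\asymp I(0)$ for $|t|\le1$. Moving it to the left shows the same for $|a^\beta t|\le1$. Hence $I(0)\ll\min(1,|a^\beta|)\int_FI(t)\,dt$, which is the assertion.
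\end{proof}

With $T$ trivial, this lemma and (\ref{e:hc}) show that for every algebraic subgroup $U\subseteq N$,
\begin{equation}\label{e:log}
\int_{\{u\in U:\ \sigma(u)\le t\}}\Theta(u)\,du\ll t^d\qquad(t\ge1).
\end{equation}

\begin{Lemma}\label{l:vol}
Let $V\subseteq G$ be an algebraic subgroup normalized by a cocharacter $\lambda$, let $a_j=\lambda(t_0^j)$ for $j\ge0$, and let $B$ be a compact neighborhood of $1$ in $V$. The left Haar measure of $a_j^{-1}Ba_jB$ is $\gg\delta_{\fv}(a_j)^{-1/2}e^{\rho_{\fv}(a_j)}$.
\end{Lemma}

\begin{proof}
Let $V_-$ and $V_+$ be the connected subgroups that correspond to the negative and the non-negative weights of $\lambda$. Multiplication $V_-\times V_+\to V$ is an open embedding. By left invariance, the Haar measure of $V$ pulls back to the product of a Haar measure on $V_-$ and a positive smooth measure on $V_+$. Our set contains $a_j^{-1}(B\cap V_-)a_j\,(B\cap V_+)$. The measure of the latter is a constant times $\delta_{\fv_-}(a_j)^{-1}=\delta_{\fv}(a_j)^{-1/2}e^{\rho_{\fv}(a_j)}$.
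\end{proof}

\subsection{Polynomials}

We identify unipotent groups with affine spaces by the exponential map. For a polynomial map $p$, let $[p]$ be the largest absolute value of its coefficients. We need the usual sublevel set and van der Corput estimates.

\begin{Lemma}\label{l:poly}
Let $k,D\ge1$ and $\gamma=1/(kD)$, and let $\Omega\subset F^k$ be compact. The following estimates hold uniformly for non-zero polynomials $p$ on $F^k$ of degree at most $D$.
\begin{enumerate}[(i)]
\item For $\eps>0$ we have $\vol\{x\in\Omega:|p(x)|\le\eps[p]\}\ll\eps^\gamma$.
\item Let $\chi$ be supported in $\Omega$, with $|\chi|\le1$ and Lipschitz constant $M$. If $\Lambda=[p-p(0)]\ge1$, then
\[
\Big|\int\chi(x)\psi_F(p(x))\,dx\Big|\ll\Lambda^{-\gamma/6}+M\Lambda^{-2/3}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) is the fact that polynomials are $(C,\gamma)$-good, see \cite{KT}. For (ii), choose $i$ with $[\partial_ip]\gg\Lambda$. Replace $x$ by $x+ye_i$ and average over $|y|\le\Lambda^{-2/3}$. By Taylor's formula the integral equals
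\[
\int\chi(x)\psi_F(p(x))\,m(x)\,dx+O(M\Lambda^{-2/3}+\Lambda^{-1/3}),
\]
where $m(x)$ is the average of $\psi_F(y\,\partial_ip(x))$. If $|\partial_ip(x)|\ge\Lambda^{5/6}$, then $|m(x)|\ll\Lambda^{-1/6}$. By (i), the remaining points of $\Omega$ have measure $\ll\Lambda^{-\gamma/6}$.
\end{proof}

\section{The periods under consideration}\label{s:periods}

\subsection{The period and the test coefficients}

From now on $H$ is an algebraic subgroup of $G$. It need not be connected or unimodular. We fix a homomorphism $\ell:H\to\mathbb G_a$ and put $\psi=\psi_F\circ\ell$. We use the measure $dh=\delta_{\fh}(h)^{1/2}d_lh$, where $d_lh$ is a left Haar measure, and write $\vol_H$ for the corresponding volume. The period is
\[
\cP(f)=\int_Hf(h)\psi(h)\,dh\qquad(f\in C_c(G)).
\]

Let $\pi=\mathrm{Ind}_H^G\psi$ be the unitarily induced representation. Its smooth sections with compact support in $G/H$ are the functions $v_\phi(g)=\int_H\phi(gh)\psi(h)\,dh$ with $\phi\in C_c^\infty(G)$. We call $c(g)=\langle\pi(g)v_{\phi_1},v_{\phi_2}\rangle$ a \emph{test coefficient}. With the usual normalization of the inner product,
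\[
c(g)=\cP(k_g),\qquad k_g(y)=\int_G\overline{\phi_2(x)}\,\phi_1(g^{-1}xy)\,dx.
\]
Hence, writing $\phi^*(x)=\overline{\phi(x^{-1})}$, we have
\begin{equation}\label{e:pair}
\int_Gc(g)\zeta(g)\,dg=\cP(\phi_2^**\zeta*\phi_1)
\end{equation}
for bounded measurable $\zeta$ of compact support.

\begin{Lemma}\label{l:kg}
Let $B$ be a compact symmetric neighborhood of $1$ that contains the supports of $\phi_1,\phi_2$. Then $k_g$ is supported in $BgB$, and $|k_g|\ll\Theta(g)^2$.
\end{Lemma}

\begin{proof}
The first assertion is clear. For $y,y'\in BgB$ we have $y'\in B^2yB^2$, so that
\[
|k_g(y)|\ll\vol\{x\in B:g^{-1}xy\in B\}\le\vol\{x\in B^3:g^{-1}xy'\in B^3\}.
\]
The integral of the right-hand side over all $y'\in G$ is $\vol(B^3)^2$. Now apply (\ref{e:xi}).
\end{proof}

\subsection{Tempered functions}

Let $\cC(G)$ be the Harish-Chandra Schwartz space, and let $\cC^w(G)$ be the LF-space of tempered functions, also called the weak Schwartz space; see \cite[Sect.~1.5]{BP}. For $F=\R$, a smooth function lies in $\cC^w(G)$ if, for some $m$, it and all its two-sided derivatives are $O(\Xi\sigma^m)$. For $p$-adic $F$, it must be $O(\Xi\sigma^m)$ and bi-invariant under a compact open subgroup. The subspace $C_c^\infty(G)$ is dense in $\cC^w(G)$. The smooth matrix coefficients of an irreducible tempered representation lie in $\cC^w(G)$ and depend continuously on the vectors.

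A Lipschitz norm will allow us to treat all fields at once.

\begin{Defi}
For $\eta\ge0$ let $\nu_\eta(f)\in[0,\infty]$ be the least $C$ such that
\[
|f(g)|\le C\,\Theta(g)\|g\|^\eta,\qquad
|f(xgy)-f(g)|\le C\,(|x-1|+|y-1|)\,\Theta(g)\|g\|^\eta
\]
for all $g,x,y\in G$ with $|x-1|,|y-1|\le\frac12$.
\end{Defi}

For $\eta>0$ this is a continuous norm on $\cC^w(G)$. The inequality $\Theta(gg')\ge\Theta(g)\Theta(g')$ implies $\nu_0(\Theta)<\infty$.

\begin{Lemma}\label{l:transl}
Given $\eta$, there is a $C$ such that $\nu_\eta(f(s\,\cdot\,))\ll\|s\|^C\nu_\eta(f)$ for all $f$ and all $s\in G$. The same holds for right translations.
\end{Lemma}

\begin{proof}
Translation by $s$ changes the weight $\Theta\|\cdot\|^\eta$ by at most a constant times a power of $\|s\|$. Write $sxgy=x'sgy$, where $|x'-1|\le\|s\|^2|x-1|$. If $|x'-1|\le\frac12$, use the second inequality in the definition. Otherwise $1\le2\|s\|^2|x-1|$, and the first inequality suffices. Right translations are treated in the same way.
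\end{proof}

\subsection{Subcritical pairs}

Let $H=S\ltimes U$ be a Levi decomposition, with $U$ the unipotent radical, and let $A_H$ be a maximal split torus of $S$. Then $\ell$ vanishes on $S$, and $dh=\delta_{\fu}(s)^{1/2}\,du\,ds$ for $h=su$.

\begin{Defi}\label{d:sub}
The pair $(H,\ell)$ is \emph{subcritical} if both of the following conditions hold.
\begin{enumerate}[(a)]
\item $\rho_{\fh}(Y)<\rho_{\fg/\fh}(Y)$ for all non-zero $Y\in\fa_{A_H}$.
\item $U\cap\ker\ell$ contains no horospherical subgroup of $G$.
\end{enumerate}
\end{Defi}

By Borel and Tits \cite{BT}, there is a parabolic subgroup $Q$ that contains the normalizer of $U$ and has $U$ in its unipotent radical $N_Q$. By Mostow \cite{Mo}, the reductive subgroup $S$ lies in a Levi factor $L$ of $Q$. The statements below are invariant under conjugation of $(H,\ell)$, so we may and do assume that
\begin{equation}\label{e:pos}
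P\subseteq Q,\qquad U\subseteq N_Q\subseteq N,\qquad S\subseteq L,\qquad A_H\subseteq A\subseteq L.
\end{equation}
By Lemma \ref{l:horo}, condition (b) then says that $N_\alpha\not\subseteq U\cap\ker\ell$ for each $\alpha\in\Delta$. Thus both conditions amount to finitely many checks in linear algebra.

\section{Main theorems}\label{s:main}

\subsection{Convergence}

\begin{Thm}\label{t:main}
The following conditions are equivalent.
\begin{enumerate}[(i)]
\item The pair $(H,\ell)$ is subcritical.
\item The period $\cP$ extends from $C_c^\infty(G)$ to a continuous linear form on $\cC^w(G)$.
\item All test coefficients belong to $\cC(G)$.
\item All test coefficients belong to $L^2(G)$.
\item There is a $p<2$ such that all test coefficients belong to $L^p(G)$.
\end{enumerate}
If $\ell=0$, they are also equivalent to each of the following.
\begin{enumerate}[(i)]\setcounter{enumi}{5}
\item $\int_H\Xi(h)\,dh<\infty$.
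\item $\int_H\Xi(h)\|h\|^\eta\,dh<\infty$ for some $\eta>0$.
\end{enumerate}
\end{Thm}

The proof is given in Section \ref{s:equiv}. The function $\Xi$ is a tempered matrix coefficient, and every smooth matrix coefficient of an irreducible tempered representation is $O(\Xi)$. Hence (vi) says that $G/H$ is strongly tempered. For periods taken modulo a central torus $Z\subseteq H$, one applies the theorem to $G/Z$.

\begin{Rem}
Let $G$ be real and semisimple, and let $p_{G/H}$ be the infimum of the exponents $p\ge1$ for which all test coefficients with $\ell=0$ lie in $L^p(G)$. By \cite{BK2}, $p_{G/H}\le2$ if and only if $\rho_{\fh}\le\rho_{\fg/\fh}$. For such $H$, the theorem shows that $p_{G/H}=2$ precisely when equality holds at a non-zero point or $U$ contains a horospherical subgroup.
\end{Rem}

\subsection{Power saving}

\begin{Thm}\label{t:saving}
Let $(H,\ell)$ be subcritical. There is an $\eta>0$ such that
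\begin{equation}\label{e:saving}
|\cP(f)|\ll\nu_\eta(f)\qquad(f\in C_c(G)).
\end{equation}
For unipotent $H$, the exponent $\eta$ can be chosen to depend only on $G\subseteq\mathrm{GL}_n$.
\end{Thm}

This is proved in Sections \ref{s:unip} and \ref{s:general}. By Section \ref{ss:conv}, it follows that for unipotent $H$ the exponents in (v) and (vii) can also be chosen independently of $(H,\ell)$.

\subsection{The Plancherel formula and Whittaker induction}

For a subcritical pair we denote the extension in Theorem \ref{t:main}(ii) again by $\cP$. For smooth vectors $v,w$ of an irreducible tempered representation $\tau$, put
\[
\cP_\tau(v,w)=\cP\big(\langle\tau(\cdot)v,w\rangle\big).
\]
Let $\mu$ be the Plancherel measure of $G$, and let $\check\phi(x)=\phi(x^{-1})$. The next result extends the formulas in \cite[Sects.~6.2--6.3]{SV}.

\begin{Cor}\label{c:planch}
Let $(H,\ell)$ be subcritical. Then $\cP_\tau$ is a continuous positive semi-definite Hermitian form, and $\cP_\tau(\tau(h)v,w)=\delta_{\fh}(h)^{1/2}\psi(h)^{-1}\cP_\tau(v,w)$ for $h\in H$. For $\phi\in C_c^\infty(G)$,
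\[
\|v_\phi\|^2=\int\sum_v\cP_\tau\big(\tau(\check\phi)v,\tau(\check\phi)v\big)\,d\mu(\tau),
\]
where $v$ runs over an orthonormal basis of $\tau$ consisting of smooth vectors.
\end{Cor}

\begin{proof}
The transformation rule of $\cP$ under right translation by $h$ extends from $C_c^\infty(G)$ by continuity. Let $c=\langle\pi(\cdot)v_\phi,v_\phi\rangle\in\cC(G)$. By truncation, (\ref{e:pair}) extends to functions $\zeta=O(\Xi)$. For $\zeta=\langle\tau(\cdot)v,w\rangle$ it gives
\[
\langle\tau(c)v,w\rangle=\cP_\tau\big(\tau(\check\phi)v,\tau(\check\phi)w\big).
\]
Since $c$ is a positive definite Schwartz function, it is a positive element of the reduced $C^*$-algebra of $G$. Hence $\tau(c)\ge0$. Letting $\phi$ run through an approximate identity gives $\cP_\tau(v,v)\ge0$. The last assertion is now Harish-Chandra's formula $c(1)=\int\operatorname{tr}\tau(c)\,d\mu(\tau)$.
\end{proof}

Let $(X_+,X_0,X_-)$ be an $\mathfrak{sl}_2$-triple in $\fg$, and let $\fg(i)$ be the eigenspaces of $\operatorname{ad}X_0$. Put $\fu=\bigoplus_{i\ge2}\fg(i)$, and let $S$ be a reductive subgroup that centralizes the triple. On $H=S\ltimes\exp\fu$ define $\ell(s\exp X)=(X_-|X)$.

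\begin{Cor}\label{c:whit}
For this pair, $\cP$ extends continuously to $\cC^w(G)$ if and only if
\[
2\rho_{\fs}<\rho_{\fg(0)}+2\rho_{\fg(1)}\quad\text{on }\fa_{A_H}\setminus\{0\}.
\]
In particular, it extends for every triple when $S$ is compact.
\end{Cor}

\begin{proof}
As $\fg(i)$ and $\fg(-i)$ are dual $S$-modules, the inequality is condition (a). Suppose that $U\cap\ker\ell$ contains the unipotent radical of a parabolic subgroup $Q'$. Taking orthogonal complements, we find that $\fq'$ contains $X_-$ and all $\fg(i)$ with $i\ge0$. These generate $\fg$, so $Q'=G$. Thus (b) always holds.
\end{proof}

For an even triple the inequality says that $S$ is strongly tempered in the centralizer of $X_0$. In \cite{WZ} this property of the inducing pair serves as the definition of a strongly tempered Whittaker induction. The corollary shows that it is necessary and sufficient for the period to extend.

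\section{Proof of Theorem \ref{t:saving} for unipotent subgroups}\label{s:unip}

\subsection{Reduction to an equivalent estimate}\label{ss:red}

For integers $j\ge0$ put
\[
G_j=\big\{g:\big|\log\|g\|-j\big|\le1\big\},\qquad
\chi_j(g)=\max\big(0,1-\big|\log\|g\|-j\big|\big).
\]
Then $\sum_j\chi_j=1$. By submultiplicativity of the norm, $|\chi_j(xgy)-\chi_j(g)|\ll|x-1|+|y-1|$ for $|x-1|,|y-1|\le\frac12$. It follows that $\nu_0(\chi_jf)\ll e^{\eta j}\nu_\eta(f)$. Moreover, $\nu_\eta(f)\ll e^{-\eta j}\nu_0(f)$ if $f$ is supported in $G_j$. Hence (\ref{e:saving}) implies
\begin{equation}\label{e:shell}
|\cP(f)|\ll e^{-\eta j}\qquad(j\ge0,\ \operatorname{supp}f\subseteq G_j,\ \nu_0(f)\le1),
\end{equation}
and (\ref{e:shell}) implies (\ref{e:saving}) for every smaller exponent. This applies to arbitrary $H$.

In the rest of this section $H=U\subseteq N$ satisfies (b). We may assume that $N$ is non-trivial. Choose an integer $m\ge1$ and cocharacters $\lambda_\alpha$ of $A$ such that $\langle\beta,\lambda_\alpha\rangle=m\delta_{\alpha\beta}$ for $\alpha,\beta\in\Delta$. For $z\in(F^\times)^\Delta$ put $a(z)=\prod_\alpha\lambda_\alpha(z_\alpha)$.

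\subsection{The mass of $\Theta$ on $N$}

Suppose that for each $\alpha\in\Delta$ a non-zero linear form $\mu_\alpha$ on $\fg_\alpha$ is given. For $n\in N$ let $\mu_\alpha(n)$ be its value on the $\fg_\alpha$-component of $\log n$, and put
\[
r(n)=\max_{\alpha\in\Delta}|\mu_\alpha(n)|.
\]
Estimates of the following type are known from \cite[Sect.~6.3]{SV} and \cite[App.~B]{BP}. We give a direct proof, which also provides the required uniformity.

\begin{Prop}\label{p:mass}
For every $\theta>0$ there is an $\eta_1>0$, depending only on $\theta$ and $G$, such that
\[
\int_N\Theta(n)\,\|n\|^{\eta_1}(1+r(n))^{-\theta}\,dn<\infty.
\]
\end{Prop}

\begin{proof}
Let $b=a(t_0,\dots,t_0)$ and $R=|t_0|^m$, so that $r(bnb^{-1})=R\,r(n)$. Choose a compact neighborhood $\Omega$ of $1$ in $N$ with $b^{-1}\Omega b\subseteq\Omega$, and let $\omega$ be the closure of $\Omega\setminus b^{-1}\Omega b$. Then $1\notin\omega$, and $N$ is covered by $\Omega$ and the sets $\omega_j=b^j\omega b^{-j}$, $j\ge1$.

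For $\bar u\in\bar N$ and $n\in N$ with $\bar un\in N\bar P$, write $\bar un=(\bar u\cdot n)\bar p$ with $\bar u\cdot n\in N$ and $\bar p\in\bar P$. This describes the action of $\bar N$ on $G/\bar P$ in the chart $N$. Choose a compact symmetric neighborhood $\bar B$ of $1$ in $\bar N$ with $\bar B^2\omega\subseteq N\bar P$. Then $\omega'=\bar B\cdot\omega$ is compact, $1\notin\omega'$, and $\bar B\omega'\subseteq N\bar P$. Put $\Theta_j(n)=\Theta(b^jnb^{-j})$. Conjugation by $b^j$ keeps each compact subset of $\bar P$ bounded, uniformly in $j\ge0$. Therefore
\begin{equation}\label{e:quasi}
\Theta_j(\bar u\cdot n)\asymp\Theta_j(n)\qquad(j\ge0,\ \bar u\in\bar B,\ n\in\omega').
\end{equation}

We claim that for some $\gamma>0$ depending only on $G$,
\begin{equation}\label{e:sub}
\vol\{\bar u\in\bar B:r(\bar u\cdot n)\le\eps\}\ll\eps^\gamma\qquad(n\in\omega',\ \eps>0).
\end{equation}
Let $n\in\omega'$. Then $\bar Nn\bar P=\bar Pw\bar P$ for an element $w\ne1$ of the restricted Weyl group. If $w=s_{\alpha_1}\cdots s_{\alpha_l}$ is reduced, this double coset is the product of the sets $\bar Ps_{\alpha_i}\bar P$. The $i$-th factor contains $N_{(\alpha_i)}\setminus\{1\}$ and thus has $1$ in its closure. Consequently $N_{(\alpha_1)}$ lies in the closure of $\bar Pw\bar P$. As $N\bar P\simeq N\times\bar P$ is open, $N_{(\alpha_1)}$ also lies in the closure of $N\cap\bar Pw\bar P$, which is the set of all points $\bar u\cdot n$. Hence $\bar u\mapsto\mu_{\alpha_1}(\bar u\cdot n)$ is not identically zero.

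The condition $\bar un\in N\bar P$ defines an affine open subset of the affine space $\bar N\times N$. This subset is therefore the non-vanishing set of a polynomial $p_0$. After replacing $p_0$ by a power, we have $\mu_\alpha(\bar u\cdot n)=p_\alpha(\bar u,n)/p_0(\bar u,n)$, with polynomials $p_\alpha$ whose degrees are bounded in terms of $G$. We have just seen that the continuous function $\max_\alpha[p_\alpha(\cdot,n)]$ has no zero on $\omega'$, so it has a positive lower bound there. Since $p_0$ is bounded on $\bar B\times\omega'$, the claim follows from Lemma \ref{l:poly}(i).

For each $\bar u\in\bar B$ we have $\omega\subseteq\bar u\cdot\omega'$, and the Jacobians of the maps $n\mapsto\bar u\cdot n$ are uniformly bounded on $\omega'$. By (\ref{e:quasi}),
\[
\int_{\{n\in\omega:\ r(n)\le\eps\}}\Theta_j(n)\,dn\ll\int_{\{n\in\omega':\ r(\bar u\cdot n)\le\eps\}}\Theta_j(n)\,dn.
\]
Average over $\bar u\in\bar B$, apply (\ref{e:sub}), and conjugate by $b^j$. In view of (\ref{e:log}) this gives
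\[
\int_{\{n\in\omega_j:\ r(n)\le\eps R^j\}}\Theta(n)\,dn\ll\eps^\gamma\int_{b^j\omega'b^{-j}}\Theta(n)\,dn\ll\eps^\gamma j^d.
\]
Take $\eps=R^{-j/2}$ and use (\ref{e:log}) on the rest of $\omega_j$. The contribution of $\omega_j$ to the integral in the proposition is then
\[
\ll\|b\|^{2\eta_1j}\,j^d\,(R^{-\gamma j/2}+R^{-\theta j/2}),
\]
which is summable for small $\eta_1$.
\end{proof}

\subsection{An oscillatory integral}\label{ss:osc}

Choose a chain of subalgebras from $\fu$ to $\fn$, each an ideal of codimension one in the next, obtained by successively adjoining $X_1,\dots,X_l$. Every $n\in N$ has a unique expression
\[
n=\iota(q(n))\,u(n),\qquad \iota(q)=\exp(q_lX_l)\cdots\exp(q_1X_1),
\]
with $q(n)\in F^l$ and $u(n)\in U$. Put $\tilde\ell(n)=\ell(u(n))$, so that
\begin{equation}\label{e:ext}
\tilde\ell(1)=0,\qquad\tilde\ell(nu)=\tilde\ell(n)+\ell(u)\qquad(u\in U).
\end{equation}
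By the Campbell--Hausdorff formula, $q$ and $\tilde\ell$ are polynomial maps whose degrees are bounded in terms of $\dim N$. The common kernel of their differentials at $1$ is the Lie algebra of $\ker\ell$.

For $\xi=(x,y,z)\in N\times N\times F^\Delta\simeq F^k$ put
\[
T_\xi n=x\,a(z)\,n\,a(z)^{-1}y.
\]
This is polynomial in $(\xi,n)$, and thus also defined when some $z_\alpha$ vanishes. Let $\Lambda_1(n)$ be the largest absolute value of a coefficient of $\xi\mapsto q(T_\xi n)$, with $\Lambda_1=0$ if $U=N$. Let $\Lambda_2(n)$ be the largest absolute value of a non-constant coefficient of $\xi\mapsto\tilde\ell(T_\xi n)$. Condition (b) enters through the next lemma.

\begin{Lemma}\label{l:forms}
The non-zero forms $\mu_\alpha$ can be chosen so that $r\le\max(\Lambda_1,\Lambda_2)$.
\end{Lemma}

\begin{proof}
Let $\Phi=(q,\tilde\ell)$, and let $X$ be the $\fg_\alpha$-component of $\log n$. Expand $\Phi(T_\xi n)$ in monomials in $z$. Since $\alpha$ is simple, the coefficient of $z_\alpha^m$ is
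\[
\frac{d}{dt}\Big|_{t=0}\Phi\big(x\exp(tX)y\big).
\]
This is a polynomial map in $(x,y)$ whose coefficients are linear forms in $X\in\fg_\alpha$. Suppose that all these forms are zero. Taking $y=x^{-1}$ shows that $\Ad(N)\fg_\alpha$ lies in the Lie algebra of $\ker\ell$. By Lemma \ref{l:horo} we get $N_\alpha\subseteq\ker\ell$, contrary to (b). Hence one of the forms is non-zero, and we take it as $\mu_\alpha$.
\end{proof}

We fix this choice of the $\mu_\alpha$.

\begin{Lemma}\label{l:kernel}
There is a $\theta>0$, depending only on $G$, with the following property. Let $\phi$ on $F^k$ and $\chi$ on $F^l$ be supported in fixed compact sets, and let $M$ bound their absolute values and Lipschitz constants. Then
\[
K(n)=\int\phi(\xi)\,\chi\big(q(T_\xi n)\big)\,\psi_F\big(\tilde\ell(T_\xi n)\big)\,d\xi
\]
satisfies $|K(n)|\ll M^2(1+r(n))^{-\theta}$.
\end{Lemma}

\begin{proof}
We may assume that $M=1$ and $\Lambda=\max(\Lambda_1(n),\Lambda_2(n))\ge1$. Let $\gamma$ be the exponent of Lemma \ref{l:poly} for the degrees at hand. If $\Lambda_1(n)\ge\Lambda^{1/2}$, then by part (i) of that lemma the support of the integrand has measure $\ll\Lambda^{-\gamma/2}$. Otherwise $\Lambda_2(n)=\Lambda$, and the amplitude $\phi(\xi)\chi(q(T_\xi n))$ has Lipschitz constant $\ll\Lambda^{1/2}$. Part (ii) then gives $|K(n)|\ll\Lambda^{-\gamma/6}+\Lambda^{-1/6}$. By Lemma \ref{l:forms} we may take $\theta=\gamma/6$.
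\end{proof}

\subsection{The estimate for the period}

Let $f$ be supported in $G_j$ with $\nu_0(f)\le1$. Let $0<\eps\le\eps_0$, where $\eps_0$ is a small constant. Choose probability densities $\phi_1$ on $N$ and $\phi_2$ on $F^k$, supported within distance $\eps$ of $1$ and of $(1,1,(1,\dots,1))$, respectively. We can arrange that their values and Lipschitz constants are $O(\eps^{-C})$, with $C$ depending only on $G$. Put
\[
I=\int_U\int_N\int_{F^k}\phi_1(n')\,\phi_2(\xi)\,f\big(T_\xi^{-1}(n'u)\big)\,\psi(u)\,d\xi\,dn'\,du.
\]
On the supports of $\phi_1$ and $\phi_2$ we have $T_\xi^{-1}(n'u)=g_1ug_2$ with $|g_i-1|\ll\eps$. The difference $f(g_1ug_2)-f(u)$ is $O(\eps\,\Theta(u))$, and it vanishes unless $\sigma(u)\ll1+j$. By (\ref{e:log}),
\[
|\cP(f)-I|\ll\eps(1+j)^d.
\]
The substitution $n'=(T_\xi n)u^{-1}$ gives
\[
I=\int_Nf(n)\int_{F^k}\phi_2(\xi)\,\delta_{\fn}(a(z))\,\Psi(T_\xi n)\,d\xi\,dn,\qquad
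\Psi(n)=\int_U\phi_1(nu^{-1})\psi(u)\,du.
\]
Since $\Psi(nu)=\Psi(n)\psi(u)$, we have $\Psi(n)=\chi(q(n))\psi_F(\tilde\ell(n))$ with $\chi=\Psi\circ\iota$. The function $\chi$ is supported in a fixed compact set, and its values and Lipschitz constant are $O(\eps^{-C})$. Lemma \ref{l:kernel} and Proposition \ref{p:mass} now yield
\[
|I|\ll\eps^{-2C}\int_{N\cap G_j}\Theta(n)(1+r(n))^{-\theta}\,dn\ll\eps^{-2C}e^{-\eta_1j}.
\]
With $\eps=\eps_0e^{-\eta_1j/(2C+1)}$ we obtain (\ref{e:shell}) for every $\eta<\eta_1/(2C+1)$. This bound depends only on $G$, and Theorem \ref{t:saving} is proved for unipotent $H$.\qed

\section{Proof of Theorem \ref{t:saving} for general subgroups}\label{s:general}

Let $H=S\ltimes U$ be as in (\ref{e:pos}), and assume that $(H,\ell)$ is subcritical.

\subsection{Decay along the Levi factor}

We compare $H$ with the parabolic subgroup $Q$ that contains it, as is done for temperedness in \cite{BK2}.

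\begin{Lemma}\label{l:levi}
There is a $\kappa>0$ such that
\[
\int_S\|s\|^\kappa J(s)\,ds<\infty,\qquad\text{where}\quad
J(s)=\delta_{\fu}(s)^{1/2}\int_U(\Theta\sigma^{-d})(su)\,du.
\]
\end{Lemma}

\begin{proof}
We have $\rho_{\fg}=\rho_{\fl}+2\rho_{\fn_Q}$. Thus Lemma \ref{l:thick} and (\ref{e:hc}) give
\[
J(a)\ll e^{-\rho_{\fn_Q/\fu}(a)-\rho_{\fl}(a)/2}=e^{\rho_{\fu}(a)-\rho_{\fg}(a)/2}\qquad(a\in A_H).
\]
Let $\Gamma=\{\lambda(t_0):\lambda\in X_*(A_H)\}$. By the Cartan decomposition, $S=\Omega\Gamma\Omega$ for a compact set $\Omega\subseteq S$, and $\vol(\Omega a\Omega)\ll e^{\rho_{\fs}(a)}$. Since $S$ normalizes $U$, we have $J\asymp J(a)$ on $\Omega a\Omega$. The integral is therefore at most a constant times
\[
\sum_{a\in\Gamma}\|a\|^\kappa\,e^{(\rho_{\fh}(a)-\rho_{\fg/\fh}(a))/2}.
\]
By (a) and homogeneity, the exponent is bounded above by a negative multiple of $|\log a|$. As $\log$ maps $\Gamma$ bijectively onto a lattice, the sum converges for small $\kappa$.
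\end{proof}

\subsection{The estimate for the period}

Let $f$ be supported in $G_j$ with $\nu_0(f)\le1$, and let $\eps>0$. We split
\[
\cP(f)=\int_S\delta_{\fu}(s)^{1/2}\int_Uf(su)\psi(u)\,du\,ds
\]
at $\|s\|=e^{\eps j}$. By Lemma \ref{l:levi}, the part with $\|s\|>e^{\eps j}$ is $\ll(1+j)^de^{-\kappa\eps j}$.

The pair $(U,\ell|_U)$ is subcritical, so it satisfies (\ref{e:saving}) with some exponent $\eta_0>0$. By Lemma \ref{l:transl},
\[
\Big|\int_Uf(su)\psi(u)\,du\Big|\ll\|s\|^C\nu_{\eta_0}(f)\ll\|s\|^Ce^{-\eta_0j}.
\]
The function $\delta_{\fu}$ and the volume of norm balls in $S$ grow at most polynomially in the norm. Hence the part with $\|s\|\le e^{\eps j}$ is $\ll e^{(C'\eps-\eta_0)j}$, where $C'>0$ does not depend on $\eps$. Taking $\eps=\eta_0/(2C')$ proves (\ref{e:shell}) for some $\eta>0$, and with it Theorem \ref{t:saving}.\qed

\section{Proof of Theorem \ref{t:main}}\label{s:equiv}

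The implications (iii)$\Rightarrow$(iv) and (vii)$\Rightarrow$(vi) are clear. So is (v)$\Rightarrow$(iv), because matrix coefficients are bounded.

Assume (ii). By Lemma \ref{l:kg}, applied also to derivatives of $\phi_1$ and $\phi_2$, the functions $\Theta(g)^{-1}\sigma(g)^ik_g$ with $g\in G$ form a bounded subset of $\cC^w(G)$, for each $i\ge0$. Hence $|c|\ll\Theta\sigma^{-i}$ for every $i$. Derivatives of test coefficients are again test coefficients, so (iii) follows.

It remains to derive (ii), (v) and (vii) from (i), and to show that (iv) and (vi) fail when (i) does.

\subsection{The case of convergence}\label{ss:conv}

Assume (i). Then (\ref{e:saving}) and (\ref{e:shell}) hold for some $\eta>0$. By Section \ref{ss:red}, the series $\sum_j\cP(\chi_jf)$ converges absolutely and is $O(\nu_{\eta/2}(f))$. This gives the extension in (ii).

Lemma \ref{l:kg} shows that $\nu_\eta(k_g)\ll\Theta(g)\|g\|^{-\eta}$. Thus every test coefficient satisfies
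\[
|c(g)|\ll\Theta(g)\|g\|^{-\eta}.
\]
For $p<2$ it follows that $|c(g)|^p\ll\Theta(g)^2\|g\|^{C(2-p)-p\eta}$. By (\ref{e:xi}) this is integrable when $p$ is close to $2$, which proves (v).

Finally, if $\ell=0$, then (\ref{e:shell}) gives $\int_H\chi_j\Theta\,dh\ll e^{-\eta j}$. This proves (vii) for every exponent smaller than $\eta$.

\subsection{The case of divergence}

We now assume that $(H,\ell)$ is not subcritical, and we keep the position (\ref{e:pos}). As in \cite{BL}, matrix coefficients will be compared with the volumes of the sets $H\cap BgB$. We must also ensure that $\psi$ does not oscillate on these sets.

\begin{Prop}\label{p:div}
There is a sequence $g_j\to\infty$ in $G$ with the following properties.
\begin{enumerate}[(1)]
\item For every compact neighborhood $B$ of $1$, we have $\vol_H(H\cap Bg_jB)\gg\Theta(g_j)^{-1}$ for all large $j$.
\item If $B$ is small enough, then $\operatorname{Re}\psi\ge\frac12$ on $H\cap Bg_jB$ for all $j$.
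\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Ad (1), when (a) fails.} The set where $\rho_{\fh}\ge\rho_{\fg/\fh}$ is a finite union of rational polyhedral cones. It therefore contains a non-zero cocharacter $\lambda$ of $A_H$. Put $g_j=\lambda(t_0^j)\in L$. Lemma \ref{l:vol} with $V=H$ gives
\[
\vol_H(H\cap Bg_jB)\gg e^{\rho_{\fh}(g_j)}\ge e^{\rho_{\fg}(g_j)/2}\asymp\Theta(g_j)^{-1}.
\]

\emph{Ad (1), when (b) fails.} There is an $\alpha\in\Delta$ with $N_\alpha\subseteq U\cap\ker\ell$. Let $G_\alpha$ be the standard Levi subgroup whose only simple root is $\alpha$. Write $N=N_{(\alpha)}\ltimes V$, where $V$ corresponds to the positive roots that are not multiples of $\alpha$. The group $G_\alpha$ normalizes $V$. Choose a cocharacter $\lambda$ of $A$ with $s_\alpha\lambda=-\lambda$ and $\langle\alpha,\lambda\rangle>0$. Fix $n_0\in N_{(\alpha)}\setminus\{1\}$ and put
\[
a_j=\lambda(t_0^j),\qquad g_j=a_jn_0a_j^{-1}\in N_{(\alpha)}.
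\]

By the Bruhat decomposition of $G_\alpha$, each $n\in N_{(\alpha)}\setminus\{1\}$ can be written as $\bar u_1w\bar u_2$, where $\bar u_i\in\bar N_{(\alpha)}$ and $w$ represents $s_\alpha$. The three factors depend continuously on $n$, and
\begin{equation}\label{e:bruhat}
a_jna_j^{-1}=(a_j\bar u_1a_j^{-1})\,a_j^2\,w\,(a_j\bar u_2a_j^{-1}).
\end{equation}
The outer factors tend to $1$, uniformly for $n$ near $n_0$. In particular $g_j\to\infty$, and
\begin{equation}\label{e:size}
\Theta(g_j)^{-1}\asymp e^{\rho_{\fg}(a_j)}=\delta_{\fn_{(\alpha)}}(a_j)\,e^{2\rho_{\fv}(a_j)}.
\end{equation}
Choose a compact symmetric neighborhood $B_1$ of $1$ with $B_1^4\subseteq B$. By (\ref{e:bruhat}) there is a compact neighborhood $\omega$ of $n_0$ in $N_{(\alpha)}\setminus\{1\}$ such that $\omega_j=a_j\omega a_j^{-1}$ lies in $B_1g_jB_1$ for large $j$. The measure of $\omega_j$ is a constant times $\delta_{\fn_{(\alpha)}}(a_j)$.

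Write $N=N_\alpha\rtimes N'$, where $N'$ corresponds to the positive roots that do not involve $\alpha$. With $V'=V\cap N_\alpha$ we have $V=V'\rtimes N'$ and $N_\alpha=N_{(\alpha)}\ltimes V'$. Choose a compact neighborhood $B_V\subseteq B_1$ of $1$ in $V$ such that the projection $N\to N'$ maps $B_V^2$ into $B_1$. For $n\in\omega_j$ consider
\[
E_n=n^{-1}B_VnB_V\subseteq V.
\]
By (\ref{e:bruhat}), $n=k_1a_j^2k_2$ with $k_1,k_2$ in a fixed compact subset of $G_\alpha$. Also $\delta_{\fv}(a_j)=1$, since $s_\alpha$ permutes the roots of $V$. Lemma \ref{l:vol} therefore gives $\vol(E_n)\gg e^{2\rho_{\fv}(a_j)}$.

The projection $N\to N'$ sends $n$ to $1$, so it maps $E_n$ into $B_1$. By Fubini's theorem there is an $n'\in N'\cap B_1$ such that $\{v\in V':vn'\in E_n\}$ has measure $\gg e^{2\rho_{\fv}(a_j)}$. For each such $v$, the element $nv$ lies in
\[
Z_j=N_\alpha\cap B_1^2g_jB_1^3.
\]
Integrating over $n\in\omega_j$ and using (\ref{e:size}), we find that $\vol_{N_\alpha}(Z_j)\gg\Theta(g_j)^{-1}$.

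Finally, let $B_H=B_1\cap H$. Then
\[
\vol_{N_\alpha}(Z_j)\int_{B_H}d_lh=\int_H\vol_{N_\alpha}(Z_j\cap hB_H)\,d_lh.
\]
The integrand on the right is at most $\vol_{N_\alpha}(N_\alpha\cap B_H^2)$. It is supported in $Z_jB_H\subseteq H\cap Bg_jB$, and $\delta_{\fh}\asymp1$ on $Z_jB_H$. This proves (1).

\emph{Ad (2).} The construction in Section \ref{ss:osc}, which does not use (b), gives a regular function on $N_Q$ satisfying (\ref{e:ext}). All such functions form an affine space that is stable under conjugation by $S$. Since $S$ is linearly reductive, we may choose one, again denoted $\tilde\ell$, that is $S$-invariant.

Let $h\in H\cap Bg_jB$, with $B$ small. Then
\[
h=n_1l_1\,x\,l_2n_2,\qquad x=\bar n_1g_j\bar n_2,
\]
with $n_i\in N_Q$, $l_i\in L$ and $\bar n_i\in\bar N_Q$ close to $1$. As $h\in Q$, we have $x\in Q$. In the first case above $g_j\in L$, and hence $x\in Q\cap\bar Q=L$.

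In the second case $x$ lies in the parabolic subgroup $G_\alpha\bar N$. Write $x=ln$ with $l\in L$ and $n\in N_Q$. Conjugate $x$ by elements of $A$ that centralize $L$ and contract $N_Q$, and pass to the limit. This shows that $l\in G_\alpha\bar N$. Thus $n\in N\cap G_\alpha\bar N=N_{(\alpha)}\subseteq N_\alpha$. Since $N_\alpha\subseteq N_Q$, the group $N_\alpha$ is normal in $Q$. It is contained in $\ker\ell$, so we may remove the factor $n$ without leaving $H$ or changing $\ell(h)$.

In both cases we may therefore assume that $h\in n_1Ln_2$. Writing $h=su$, we obtain $h=n_1sn_2$, that is, $n_2=(s^{-1}n_1^{-1}s)u$. By (\ref{e:ext}) and the $S$-invariance of $\tilde\ell$,
\[
\ell(h)=\tilde\ell(n_2)-\tilde\ell(n_1^{-1}).
\]
This tends to $0$ as $B$ shrinks, uniformly in $j$, and (2) follows.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{t:main}]
By (1) and (\ref{e:xi}), the integral of $\Xi$ over $H\cap Bg_jB$ has a positive lower bound for large $j$. These sets leave every compact set, so (vi) fails.

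Choose a compact symmetric neighborhood $B$ of $1$ such that (2) holds for $B^3$. Let $\phi\ge0$ be a test function of integral $1$ supported in $B$, and put $c=\langle\pi(\cdot)v_\phi,v_\phi\rangle$. Let $\zeta_j$ be the characteristic function of $B^2g_jB^2$. Then $\phi^**\zeta_j*\phi$ is non-negative, equals $1$ on $Bg_jB$, and is supported in $B^3g_jB^3$. By (\ref{e:pair}), Proposition \ref{p:div} and (\ref{e:xi}),
\[
\operatorname{Re}\int_Gc\,\zeta_j\,dg\ge\tfrac12\vol_H(H\cap Bg_jB)\gg\Theta(g_j)^{-1}\asymp\|\zeta_j\|_{L^2}
\]
for large $j$. By the Cauchy--Schwarz inequality, the integral of $|c|^2$ over $B^2g_jB^2$ has a positive lower bound. Since $g_j\to\infty$, we conclude that $c\notin L^2(G)$. Thus (iv) fails as well.
\end{proof}

\end{document}
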